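\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tan}{Tan}

\title{Densities and rectifiability in a rough Finsler setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Preiss proved that a Radon measure with positive and finite $m$-density almost everywhere is $m$-rectifiable. Casey, Goering, Toro and Wilson showed that the density may be computed with ellipsoids that depend arbitrarily on their center. We study the same question for balls of other norms.

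In every dimension and codimension, we prove Preiss' theorem for an open dense set of norms which contains all smooth norms of positive curvature. The norm may depend arbitrarily on the point, and a small gap between upper and lower density is allowed.

We prove Marstrand's theorem, that the exponent of a density is an integer, for every norm on $\R^n$.

Finally, we show that Preiss' theorem is false for general norms. We construct a finite-dimensional normed space carrying a purely unrectifiable measure whose density equals one almost everywhere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Does the existence of densities force a measure to be rectifiable when the balls are not round? We show that the answer is yes for most shapes and no for some.

The Euclidean question goes back to Besicovitch \cite{Bes}, who treated one-dimensional sets in the plane. Marstrand \cite{Mar61} and Mattila \cite{Mat75} treated sets of density one in higher dimensions, and Marstrand \cite{Mar64} proved that only integer exponents can occur. Preiss \cite{Pre} settled the problem for all Radon measures. His proof depends heavily on the inner product, and the extension to finite-dimensional normed spaces has remained open; see the introduction of \cite{DM}.

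\subsection{Densities and rectifiability}
For a norm $N$ on $\R^n$ let $B_N(a,r)=\{y:N(y-a)\le r\}$ and
\[
\theta^{s,*}_N(\mu,a)=\limsup_{r\downarrow0}\frac{\mu(B_N(a,r))}{r^s},\qquad
\theta^{s}_{N,*}(\mu,a)=\liminf_{r\downarrow0}\frac{\mu(B_N(a,r))}{r^s}.
\]
When the two agree we write $\theta^s_N(\mu,a)$. If both are positive and finite, we call their quotient the \emph{gap} $g^s_N(\mu,a)$. Otherwise we set $g^s_N(\mu,a)=\infty$. Our starting point is the density part of \cite[Theorem 1.2]{CGTW}, which is Preiss' theorem when $\Lambda$ is constant.

\begin{theorem}[\cite{CGTW}]\label{t:cgtw}
Let $\Lambda:\R^n\to GL(n,\R)$ and $N_a(x)=|\Lambda(a)^{-1}x|$. There is $\delta_n>0$ such that a Radon measure $\mu$ is $m$-rectifiable if and only if $g^m_{N_a}(\mu,a)<1+\delta_n$ for $\mu$-a.e.\ $a$.
\end{theorem}

A \emph{Minkowski norm} is a norm $N$ such that $N^2$ is smooth with positive definite Hessian on $\R^n\setminus\{0\}$. These are the norms of Finsler geometry. They are dense in the space $\mathcal N_n$ of all norms, with the topology of locally uniform convergence. Our first main theorem is proven in Section \ref{s:rect}.

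\begin{theorem}\label{t:main}
There is a continuous $GL(n,\R)$-invariant function $\delta:\mathcal N_n\to[0,1]$, positive at every Minkowski norm, with the following property. For a Radon measure $\mu$ on $\R^n$ and $m\in\{1,\dots,n-1\}$, the following are equivalent.
\begin{enumerate}
\item $\mu$ is $m$-rectifiable.
\item For $\mu$-a.e.\ $a$, any of the following hold:
\begin{enumerate}[i)]
\item $0<\theta^m_N(\mu,a)<\infty$ for every norm $N$.
\item $0<\theta^m_{N_a}(\mu,a)<\infty$ for some norm $N_a$ with $\delta(N_a)>0$.
\item $g^m_{N_a}(\mu,a)<1+\delta(N_a)$ for some norm $N_a$.
\end{enumerate}
\end{enumerate}
In particular, Preiss' theorem holds for an open dense set of norms.
\end{theorem}

\begin{remark}
The map $a\mapsto N_a$ need not be measurable. Since $\delta$ is constant on norms whose balls are ellipsoids, Theorem \ref{t:main} contains Theorem \ref{t:cgtw}. The proof does not use the Euclidean case.
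\end{remark}

\subsection{Arbitrary norms}
For general norms the theorems of Marstrand and Preiss behave differently. The first always holds.

\begin{theorem}\label{t:marstrand}
For every $n$ and every non-integer $s>0$ there is $\delta_{n,s}>0$ with the following property. If $\mu$ is a Radon measure on $\R^n$, and for $\mu$-a.e.\ $a$ some norm $N_a$ satisfies $g^s_{N_a}(\mu,a)<1+\delta_{n,s}$, then $\mu=0$.
\end{theorem}

The second can fail.

\begin{theorem}\label{t:counter}
There is $m_0$ such that, whenever $m\ge m_0$ and $n-m\ge m_0$, there are a norm $N$ on $\R^n$ and a nonzero purely $m$-unrectifiable Radon measure $\mu$ with $\theta^m_N(\mu,a)=1$ for $\mu$-a.e.\ $a$.
\end{theorem}

\begin{remark}
Thus the condition $\delta(N_a)>0$ in Theorem \ref{t:main} cannot be dropped. By approximation, in these dimensions no single gap works for all Minkowski norms. We do not classify the norms for which Preiss' theorem holds. Our counterexample is not smooth and its dimension is large. We leave open, for instance, the case of general $\ell^p$ norms.
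\end{remark}

Marstrand's theorem was known for polytopes when $s\le2$, by Lorent \cite{Lor07}, and for all norms in the plane, by Del Nin and Merlo \cite{DM}. The analyticity argument of Kirchheim and Preiss \cite{KP} covers polynomial norms. Rectifiability was proven by Lorent \cite{Lor03} for locally $2$-uniform measures in $\ell^\infty_3$, by Wilson \cite{Wil} for sets of density one in strictly convex spaces, and by Bate \cite{Bat} for $m=1$ in uniformly convex spaces. Bate also showed that the density theorem fails in general metric spaces. For $2\le m<n$, we know of no earlier proof of Preiss' theorem for a norm that is not close to a Euclidean one.

Several ideas below have predecessors. The countable decomposition in Lemma \ref{l:gamma} is the one suggested by Kirchheim in \cite{CGTW}. Step 1 of Theorem \ref{t:flat} is a version of the vanishing of nonlinear barycenters in \cite{DM}. Blowing up divergence-free fields is standard for varifolds; see \cite{DDG}. Lemma \ref{l:tube} extends the first step of the proofs, by Preiss and recently by Pigati \cite{Pig}, that a Euclidean uniform measure which is flat at infinity is flat. The rest of those proofs uses the Gaussian. We replace it by an energy estimate and a stopping time in the style of \cite{DS}. Unions of $2$-spheres were used to build uniform measures by Nimer \cite{Nim}, and the binary factor in Section \ref{s:counter} resembles the examples in \cite{Bat}.

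\section{Background and preliminaries}

\subsection{Tangent measures and uniform measures}
We write $B(x,r)$ for Euclidean balls, $T_{x,r}(y)=(y-x)/r$, and $\mu_{x,r}=r^{-s}T_{x,r}[\mu]$, where $s>0$ is the exponent under discussion. Measures converge in the weak-$*$ sense. A \emph{flat} measure is a positive multiple of Hausdorff measure on a linear subspace. A measure is $m$-rectifiable if it is absolutely continuous with respect to $\cH^m$ and carried by countably many Lipschitz images of $\R^m$. For non-integer $s$, only the zero measure is called $s$-rectifiable.

We use three facts from \cite{Mat95}.
\begin{enumerate}[(F1)]
\item If $\mu$ has finite upper $s$-density a.e.\ and $A$ is Borel, then $\mu(B(x,r)\setminus A)=o(r^s)$ for a.e.\ $x\in A$.
\item If $\mu$ is $m$-rectifiable, then for a.e.\ $x$ the measures $\mu_{x,r}$ converge to a flat measure as $r\downarrow0$.
\item For a.e.\ $x$, if $\nu\in\Tan(\mu,x)$ and $y\in\spt\nu$, then $T_{y,1}[\nu]\in\Tan(\mu,x)$.
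\end{enumerate}

Let $\cU^s_N$ be the set of $\nu$ with $0\in\spt\nu$ and $\nu(B_N(x,r))=r^s$ for all $x\in\spt\nu$ and $r>0$. This set is compact, and convergence in it implies local Hausdorff convergence of supports. A subset $\cC$ is \emph{invariant} if $\nu_{x,r}\in\cC$ whenever $\nu\in\cC$, $x\in\spt\nu$ and $r>0$. A \emph{blow-down} of $\nu$ is a limit of $\nu_{0,r_j}$ with $r_j\to\infty$. On an $m$-plane $V$, let $dv$ be the Haar measure giving mass one to $V\cap B_N(0,1)$.

\begin{lemma}\label{l:plane}
Let $\nu$ be a translate of an element of $\cU^m_N$, and let $\Omega$ be open and convex. If $\emptyset\ne\Omega\cap\spt\nu\subset V$, then $\nu=dv$ in $\Omega$.
\end{lemma}
\begin{proof}
By differentiation, in $\Omega$ the measure $\nu$ is the restriction of $dv$ to $\spt\nu$. So the closed set $\spt\nu$ has full measure in every small ball of $V$ centered on $\Omega\cap\spt\nu$. It is therefore open and closed in $V\cap\Omega$.
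\end{proof}

\subsection{The density gap}
Let $\Gamma(N,s)$ be the supremum of those $\gamma\in[1,2]$ for which every Radon measure with $g^s_N<\gamma$ a.e.\ is $s$-rectifiable.

\begin{lemma}\label{l:gamma}
The function $\Gamma(\cdot,s)$ is continuous and $GL(n,\R)$-invariant. If for $\mu$-a.e.\ $a$ some norm $N_a$ satisfies $g^s_{N_a}(\mu,a)<\Gamma(N_a,s)$, then $\mu$ is $s$-rectifiable.
\end{lemma}
\begin{proof}
Invariance is clear. If $N\le N'\le\lambda N$, the gaps for $N$ and $N'$ differ by a factor of at most $\lambda^s$. This gives continuity. It also shows that a.e.\ $a$ lies in one of the Borel sets $\{g^s_N(\mu,\cdot)<\gamma\}$, with $N$ in a fixed countable dense set and $\gamma<\Gamma(N,s)$ rational. By (F1), the restriction of $\mu$ to each of these sets is rectifiable.
\end{proof}

Call a sequence of measures $\mu_i$ and closed sets $E_i\ni0$ \emph{admissible} if, for some $\eps_i\to0$,
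\begin{enumerate}[(A1)]
\item $|r^{-s}\mu_i(B_N(x,r))-1|\le\eps_i$ for $x\in E_i$ and $0<r<1/\eps_i$;
\item $\mu_i(B(0,1/\eps_i)\setminus E_i)\le\eps_i$;
\item $\mu_i$ is purely $s$-unrectifiable, if $s$ is an integer.
\end{enumerate}
Every admissible sequence has a convergent subsequence. Its limit $\nu$ lies in $\cU^s_N$, and along it $E_i\to\spt\nu$ in the local Hausdorff sense.

\begin{lemma}\label{l:adm}
If $\Gamma(N,s)=1$, the limits of admissible sequences form a nonempty closed invariant subset of $\cU^s_N$.
\end{lemma}
\begin{proof}
For each $\eps>0$ there is a nonzero measure with gap less than $1+\eps$ a.e. By (F1) we may take it purely unrectifiable. After multiplying it by a constant, we find a compact set $E$ of positive measure on which the density ratios are within $2\eps$ of $1$, uniformly at small radii. Blowing up at a density point of $E$ gives (A1)--(A3). Closedness follows by a diagonal argument. Invariance follows by recentering at points of $E_i$.
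\end{proof}

\subsection{Results from convexity and harmonic analysis}
We use the following published results.
\begin{enumerate}[(R1)]
\item Marginals of log-concave functions are log-concave \cite{Prk}.
\item If $g$ is even and log-concave with $0<\int g<\infty$, then $x\mapsto(\int_0^\infty g(tx)\,dt)^{-1}$ is a norm \cite{Bal}.
\item If $u$ is Lipschitz on $\R^m$ and $C\ge1$, then
\[
\sum_I\ell(I)^{-2}\inf_A\int_{CI}|u-A|^2\lesssim_C\operatorname{Lip}(u)^2,
\]
where $I$ ranges over dyadic subcubes of $[0,1)^m$ and $A$ over affine maps \cite{Dor}.
\item The function $(1-|x|)_+^6$ has nonnegative Fourier transform in $\R^4$ (Askey; see \cite[Theorem 6.20]{Wen}).
\end{enumerate}
Our convention is $\hat f(\xi)=\int f(v)e^{-i\xi\cdot v}\,dv$.

\section{Flat tangents for every norm}

In this section $N$ is an arbitrary norm. We prove the following theorem and deduce Theorem \ref{t:marstrand}.

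\begin{theorem}\label{t:flat}
Every nonempty closed invariant set $\cC\subset\cU^s_N$ contains a flat measure. In particular, $s$ is an integer.
\end{theorem}
\begin{proof}
Let $L$ be a subspace of maximal dimension such that some element of $\cC$ is invariant under translations by $L$. Among these elements, choose $\nu$ for which $W=\operatorname{span}\spt\nu$ has minimal dimension. Then $L\subset W$, and we work inside $W$. Every tangent measure of $\nu$ is $L$-invariant, and by minimality its support spans $W$.

Let $k=\phi\circ N$, where $\phi$ is smooth, nonincreasing, compactly supported in $[0,\infty)$ and equal to $1$ near $0$. Write $z=(x-y)/r$. For $x\in\spt\nu$, uniformity gives
\begin{equation}\label{e:ck}
r^{-s}\!\int k(z)\,d\nu(y)=c_k,\qquad r^{-s}\!\int\phi'(N(z))N(z)\,d\nu(y)=-sc_k,
\end{equation}
where $c_k=s\int_0^\infty\phi(t)t^{s-1}dt>0$.

\emph{Step 1. For each $r$ and a.e.\ $x$, the function $k$ is differentiable at $z$ for a.e.\ $y$, and $\int\nabla k(z)\,d\nu(y)=0$.}
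Let $x$ satisfy (F3) and let $\nu'\in\Tan(\nu,x)$. If $a\in\spt\nu'$, then both $a$ and $-a$ lie in supports of tangent measures at $x$. The function $F(x)=\int k(z)\,d\nu(y)$ is Lipschitz and constant on $\spt\nu$. So its one-sided derivatives $F'(x;\pm a)$ vanish, and
\[
\int\phi'(N(z))\big[N'(z;a)+N'(z;-a)\big]\,d\nu(y)=0 .
\]
By convexity the integrand is nonpositive, so it vanishes a.e. Apply this to a basis of $W$ chosen in $\spt\nu'$. A convex function with two-sided derivatives along a basis is differentiable, and the claim follows.

\emph{Step 2. Divergence-free fields.}
Define uniformly bounded endomorphisms of $W$ by
\[
A_r(x)a=r^{-s}\int z\,\partial_ak(z)\,d\nu(y).
\]
Let $g\in C_c^\infty(W)$. Since $\nabla k$ is odd, Step 1 gives
\[
0=r^{-s-1}\!\iint(g(x)-g(y))\,\partial_ak(z)\,d\nu\,d\nu=\int\nabla g\cdot A_ra\,d\nu+O(r).
\]
Let $A$ be a weak-$*$ limit of $A_r$ in $L^\infty(\nu)$ as $r\to0$. Then $(Aa)\nu$ is divergence-free for every $a\in W$. At a Lebesgue point $x$ of $A$, every tangent measure is therefore invariant in the direction $A(x)a$. By maximality of $L$, the range of $A(x)$ lies in $L$.

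Let $\{e_i\}$ be an orthonormal basis of $L$. Integration by parts along lines parallel to $e_i$ gives $e_i\cdot A_re_i=-c_k$. Hence $\operatorname{tr}A=-c_k\dim L$. But \eqref{e:ck} gives $\operatorname{tr}A=-sc_k$, so $s=\dim L$.

Now $\nu=\cH^s|_L\times\nu''$, where $\nu''(B(0,r))$ is bounded below as $r\to0$. Thus $\nu''$ has an atom at $0$, and $\nu_{0,r}$ converges to a flat measure as $r\to0$. This measure lies in $\cC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:marstrand}]
Lemma \ref{l:adm} and Theorem \ref{t:flat} show that $\Gamma(N,s)>1$ for every $N$. By John's theorem, $\mathcal N_n/GL(n,\R)$ is compact. Apply Lemma \ref{l:gamma} with $\delta_{n,s}=\min_N\Gamma(N,s)-1$.
\end{proof}

\section{Uniform measures that are flat at infinity}\label{s:infty}

In this section $N$ is a Minkowski norm and $1\le m<n$. Set
\[
\beta_\nu(x,r)^2=r^{-m-2}\inf_\Pi\int_{B(x,r)}\dist(y,\Pi)^2\,d\nu(y),
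\]
where $\Pi$ ranges over affine $m$-planes. We do not show that a uniform measure with a flat blow-down is flat. The following weaker statement will be enough.

\begin{theorem}\label{t:defect}
Suppose $\nu\in\cU^m_N$ is not flat but has a flat blow-down. Then:
\begin{enumerate}
\item $\beta_\nu(0,R)\sim_\nu1/R$ for all large $R$.
\item For $t,\kappa>0$ and $R\ge1$, every $1$-separated set of points $x\in\spt\nu\cap B(0,R)$ with $\beta_\nu(x,t)\ge\kappa$ has at most $C(\nu,t,\kappa)R^{m-2}$ elements.
\end{enumerate}
\end{theorem}

We first set up a kernel and prove a G\aa rding inequality for it. We then compare $\nu$ with its projection to a plane, and finally prove an energy estimate.

\subsection{The kernel}
Let $V$ be the plane of the blow-down. Choose a smooth convex $\psi$ on $[0,1)$ which vanishes on $[0,\frac12]$, has $\psi''>0$ on $(\frac12,1)$, and is such that $e^{-\psi(N)}$ extends by zero to a smooth function. Let $k$ be a multiple of a dilate of this function, with $\int_Vk\,dv=1$. It is even and log-concave. The Hessian of $-\log k$ is positive definite on an open shell, which meets $V$.

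By integration by parts, $a\mapsto-\int_Vv\,\partial_ak(v)\,dv$ is a projection onto $V$. Call it $\pi$, let $Z=\ker\pi$, and write $x=v+w$ and $x'=v'+w'$ with $v,v'\in V$ and $w,w'\in Z$. These definitions do not depend on the dilation of $k$. Theorem \ref{t:defect} does not depend on the Euclidean structure. So we may assume that $V\perp Z$, that $dv$ is Lebesgue measure, and that $\spt k$ lies in the open unit ball.

Write $f_r=r^{-m}f(\cdot/r)$ for kernels. Every translate $\nu$ of an element of $\cU^m_N$ satisfies
\begin{equation}\label{e:unif}
k_r*\nu=1\quad\text{on }S:=\spt\nu,\qquad r>0 .
\end{equation}
On $V$ define the $Z$-valued function $K=\nabla_wk$ and the quadratic forms $Q=-\nabla^2_wk$ on $Z$. The function $K$ is odd, and by the choice of $Z$ its first moments vanish. Put
\[
Q_V=\int_VQ\,dv,\qquad M(\xi)=\int_VQ(v)(1-\cos\xi\cdot v)\,dv .
\]

\begin{lemma}\label{l:garding}
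The form $Q_V$ is positive definite. There are $c,C>0$ such that, for $\xi\in V$ and $a\in Z$,
\[
M(\xi)[a]+C\int_1^2|\hat K(r\xi)\cdot a|^2\,dr\ge c\min(1,|\xi|^2)|a|^2 .
\]
\end{lemma}
\begin{proof}
Take an even smooth $\zeta\ge0$, compactly supported in the shell and not identically zero on $V$. For small $\eps>0$ the function $\tilde k=ke^{\eps\zeta|w|^2}$ is log-concave. It agrees with $k$ to first order on $V$, and there $\tilde Q=-\nabla_w^2\tilde k$ satisfies $Q=\tilde Q+2\eps\zeta k\operatorname{Id}$. So nonnegativity for $\tilde Q$ gives strict positivity for $Q$ in each of the following three cases. Fix $a\neq0$ and $\xi\ne0$.

First, $t\mapsto\int_V\tilde k(v+ta)\,dv$ is even, and it is log-concave by (R1). Hence $Q_V[a]>0$. Since $M(\xi)\to Q_V$ as $|\xi|\to\infty$, the inequality holds for large $\xi$.

Second, let $g(b,t)$ be the integral of $\tilde k(v+ta)$ over $\{v\in V:\xi\cdot v=b\}$. By (R1) it is even and log-concave. By (R2), the reciprocal of
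\[
I(t)=\int_V\tilde k\big(v+t(\xi\cdot v)a\big)\,dv=|\xi|^{-1}\int_\R g(b,tb)\,db
\]
is convex. The choice of $Z$ gives $I'(0)=0$, so $I''(0)\le0$. Thus $\int Q[a](\xi\cdot v)^2\,dv>0$. Expanding the cosine proves the inequality for small $\xi$.

Third, suppose $\hat K(r\xi)\cdot a=0$ for $1\le r\le2$. By analyticity this holds for all $r$, so $\partial_tg(b,0)=0$ for all $b$. Log-concavity gives $\partial_t^2g(b,0)\le0$. (If $g(b,0)=0$, all derivatives of $\tilde k$ vanish on that hyperplane of $V$.) Integrating against $1-\cos b$ gives $M(\xi)[a]>0$. The remaining frequencies now follow by compactness.
\end{proof}

The next lemma also holds with $Q_V$ extended to $\R^n$ as $-\int_V\nabla^2k\,dv$, since this extension equals $Q_V[w]$ at $x=v+w$. We use that identification in the proof.

\begin{lemma}\label{l:tube}
Let $\nu\in\cU^m_N$ and $\nu_{0,r_j}\to dv$ with $r_j\to\infty$. Put $b_j=r_j^2\nabla(k_{r_j}*\nu)(0)$. Then $b_j\cdot x\to\frac12Q_V[w]$ for each $x\in S$, and $w$ is bounded on $S$.
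\end{lemma}
\begin{proof}
We have $r_j^2\nabla^2(k_{r_j}*\nu)\to-Q_V$ locally uniformly. The first claim follows from \eqref{e:unif} and Taylor's formula. Hence the functionals $b_j$ converge on $\operatorname{span}S\supset V$ to a linear functional $b$, with $b(x)=\frac12Q_V[w]\ge0$ on $S$. Blowing down gives $b\ge0$ on $V$, so $b|_V=0$. Thus $Q_V[w]=2b(w)$ on $S$, which bounds $w$.
\end{proof}

\subsection{The projected measure}
Let $\nu$ be any translate of an element of $\cU^m_N$ for which $w$ is bounded on $S$. Constants will depend only on $N$ and $V$ unless stated otherwise. Let $D(v,r)$ be the open ball in $V$, and define
\begin{gather*}
\rho=\pi[\nu],\qquad\sigma=\rho-dv,\qquad h(v,r)=r^{-m-1}\inf_{c\in Z}\int_{\pi^{-1}D(v,r)}|w-c|\,d\nu,\\
\alpha_j(v,r)=r^{-m}\sup\Big\{\Big|\int\varphi\,d\sigma\Big|:\varphi\in C^j_c(D(v,r)),\ |\nabla^j\varphi|\le r^{-j}\Big\}.
\end{gather*}

\begin{lemma}\label{l:alpha}
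Suppose $\pi(S)$ meets $D(v,r)$.
\begin{enumerate}
\item As $h(v,4r)\to0$, the measure $\rho_{v,r}$ tends to $dv$ in $D(0,3)$, uniformly in $\nu$.
\item $\alpha_2(v,r)\lesssim h(v,4r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize so that $v=0$, $r=1$, and the optimal $c$ for $h=h(0,4)$ is $0$. If $h\to0$, the lower mass bound forces $w\to0$ uniformly on the part of $S$ over $D(0,\frac72)$. So (1) follows from compactness and Lemma \ref{l:plane}.

For (2), the upper mass bound on $\{|w|\le1\}$ gives $\rho(D(0,1))\lesssim1+h$. Hence $\alpha_2(0,1)\lesssim1+h$. So for $\eps>0$ the supremum $A$ of $\alpha_2(v,r)/(h(v,4r)+\eps)$, over all $\nu,v,r$ as in the statement, is finite.

Fix a small $t>0$. If $h$ exceeds a threshold depending on $t$, then $\alpha_2(0,1)\le C_th$. Otherwise, by (1), $\rho(D(0,3))\lesssim1$ and $\rho(D(v,t^3))\gtrsim t^{3m}$ for all $v\in D(0,2)$. For such $v$ choose $x'\in S$ over $D(v,t^3)$ with $|w'|\le C_th$. Comparing $k_t*\rho(v')$ with $k_t*\nu(x')=1$ gives $|k_t*\sigma(v')|\le C_th$. Testing $\sigma$ against $k_t(v-\cdot)-k_t(v'-\cdot)$ then gives
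\[
|k_t*\sigma(v)|\le C_th+Ct^2\alpha_2(v,2t).
\]
Let $\varphi$ be a test function for $\alpha_2(0,1)$. Since $k$ is even, the derivatives of $\varphi-k_t*\varphi$ of order $j\le2$ are $O(t^{2-j})$. We treat this difference with a partition of unity at scale $t$, and $k_t*\varphi$ with the last estimate. This gives
\[
\alpha_2(0,1)\le C_th+Ct^2\int_{D(0,2)}\alpha_2(v,2t)\,dv\le C_th+CtA(h+\eps),
\]
because $\int_{D(0,2)}h(v,8t)\,dv\lesssim h/t$. Choose $t$ with $Ct\le\frac12$. Then $A\le2C_t$, and we let $\eps\to0$.
\end{proof}

Now assume $|w|\le\delta$ on $S$. The symbol $o(1)$ will denote a quantity that tends to zero with $\delta$, uniformly in $\nu$ and in the location. By Lemma \ref{l:alpha}(1) and a chain of balls, $\rho(q)=(1+o(1))|q|$ for all cubes $q\subset V$ of any fixed size. Define the local energy by
\[
e(v)^2=\inf_{c\in Z}\int_{\pi^{-1}D(v,20)}|w-c|^2\,d\nu,
\]
and let $c(v)$ be the minimizer. For small $\delta$, Lemma \ref{l:alpha}(2) gives
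\begin{equation}\label{e:alpha}
\alpha_2(v,5)\lesssim e(v)\lesssim\delta,\qquad\alpha_2(v,r)\lesssim1/r\quad(r\ge1).
\end{equation}
Expanding \eqref{e:unif} in $w-w'$, we obtain for $x\in S$
\begin{equation}\label{e:taylor}
\begin{split}
0={}&k_r*\sigma(v)+\frac1r\int K_r(v-v')\cdot(w-w')\,d\nu(x')\\
&-\frac1{2r^2}\int Q_r(v-v')[w-w']\,d\nu(x')\\
&+O\Big(r^{-m-3}\int_{|v-v'|\le r}|w-w'|^3\,d\nu(x')\Big).
\end{split}
\end{equation}

\begin{lemma}\label{l:linear}
Uniformly for $v\in V$ and $1\le r\le2$,
\[
\alpha_3(v,2)+\Big|\int K_r(v-v')\cdot(w'-c(v))\,d\nu(x')\Big|=o(1)\,e(v).
\]
\end{lemma}
\begin{proof}
Take any sequence with $\delta\to0$, and translate so that $v=0$ and $c(0)=0$. By \eqref{e:alpha} we may assume $e=e(0)>0$. Along a subsequence, $\sigma/e$ converges to a distribution $\sigma_\infty$ on $D(0,5)$, and $\pi[w\nu]/e$ converges to a measure $\omega$.

Over any fixed small ball in $D(0,3)$ there are points of $S$ with $|w|=O(e)$. Evaluate \eqref{e:taylor} at such points, with $0<r\le2$ fixed. The term $w\cdot K_r*\rho=w\cdot K_r*\sigma$ and the last two terms are $O(e^2)$. Dividing by $e$ and passing to the limit gives
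\[
k_r*\sigma_\infty=r^{-1}K_r*\omega
\]
on a dense subset of $D(0,3)$, hence on all of it. The moments of $K$ of order $0$ and $1$ vanish, so the right side tends to $0$ in distributions as $r\to0$. Thus $\sigma_\infty=0$ in $D(0,3)$, and then $K_r*\omega(0)=0$ for $r\le2$. The lemma follows from \eqref{e:alpha}, since bounded sets of $C^3$ test functions are precompact in $C^2$.
\end{proof}

\subsection{The energy estimate}
\begin{proposition}\label{p:energy}
If $\delta$ is small enough, then $\int_{D(0,R)}e^2\,dv\lesssim R^{m-2}$ for all $R\ge1$.
\end{proposition}
\begin{proof}
Fix a real Schwartz function $\eta_0\ge1$ on $D(0,1)$, with $\hat\eta_0$ supported in $D(0,\frac14)$. Put
\[
\eta=\eta_0(\cdot/R),\quad\chi=\eta^2,\quad\tau(v)=R^{-1}(1+|v|/R)^{-m},\quad\chi^*=\eta^2+\tau^2 .
\]
Then $\int\tau^2\lesssim R^{m-2}$. On $D(v,50)$ we have $\chi\lesssim\chi^*(v)$, and for $j\ge1$ also $|\nabla^j\eta|\lesssim_j\tau(v)$ and $|\nabla^j\chi|\lesssim_j\tau(v)\chi^*(v)^{1/2}$. We bound the finite quantity $\cE=\int\chi^*e^2\,dv$. Write $\cE^*=\cE+R^{m-2}$.

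Integrate \eqref{e:taylor} against $\chi(v)\,d\nu(x)$. Since $K$ is odd and $\rho=dv+\sigma$, the first two terms contribute $\ell(r)+P(r)$, where
\begin{align*}
\ell(r)&=\int k_r*\chi\,d\sigma+\frac1r\int w\cdot(K_r*\chi)\,d\nu,\\
P(r)&=\int\chi\,(k_r*\sigma)\,d\sigma+\frac1r\int w\cdot\big[\chi\,(K_r*\sigma)+K_r*(\chi\sigma)\big]\,d\nu .
\end{align*}

\emph{Step 1. $|\ell(1)|\lesssim R^{m-2}$.}
Let $r\ge R$. By \eqref{e:alpha}, the $j$-th derivatives of $k_r*\sigma$ and $K_r*\sigma$ are $O(r^{-1-j})$. Split $\chi$ into bumps $\chi_i$ at scale $R$, with amplitudes $a_i$ satisfying $\sum a_i\lesssim1$. By \eqref{e:alpha},
\[
\Big|\int\chi_i(k_r*\sigma)\,d\sigma\Big|\lesssim a_iR^{m-2},\qquad|K_r*(\chi_i\sigma)|\lesssim a_ir^{-m}R^{m-1},
\]
and the last function is supported in a ball of radius $O(r)$. Hence $|P(r)|\lesssim R^{m-2}$. The last two terms of \eqref{e:taylor} contribute $O(r^{-2}R^m)$. Therefore $|\ell(r)|\lesssim R^{m-2}$ for all $r\ge R$.

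Now use the formulas
\begin{align*}
k_r*\chi(v)&=\int k(z)\chi(v-rz)\,dz,\\
r^{-1}K_r*\chi(v)&=-\int_0^1\!\!\int K(z)\,z\cdot\nabla\chi(v-\theta rz)\,dz\,d\theta .
\end{align*}
They extend $\ell$ to a bounded even function on $\R$ with spectrum in $[-\frac1{2R},\frac1{2R}]$. Bernstein's inequality gives $\|\ell'\|_\infty\le\|\ell\|_\infty/2R$. It follows that $\|\ell\|_\infty\le2\sup_{r\ge R}|\ell(r)|\lesssim R^{m-2}$.

\emph{Step 2. $|P(1)|=o(1)\cE^*$.}
We have $P(1)=\int G\,d\sigma$, where
\[
G(v')=\chi(v')\,k*\sigma(v')+\int(\chi(v)+\chi(v'))\,K(v-v')\cdot w\,d\nu(x).
\]
Fix $v_0$ and split $w=(w-c(v_0))+c(v_0)$. In the constant part, use $\rho=\sigma+dv$ and $\int K=0$. With \eqref{e:alpha} this gives
\[
\|G\|_{C^3(D(v_0,2))}\lesssim\big(\chi^*e+\tau\sqrt{\chi^*}\big)(v_0).
\]
A partition of unity and Lemma \ref{l:linear} prove the claim.

At $r=1$ the cubic term of \eqref{e:taylor} contributes $O(\delta)\cE$. Steps 1 and 2 therefore show that
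\begin{equation}\label{e:upper}
H:=\frac12\iint\chi(v)\,Q(v-v')[w-w']\,d\nu\,d\nu\le o(1)\cE+CR^{m-2}.
\end{equation}

\emph{Step 3. Coercivity.}
Divide $V$ into cubes $q$ of small side $t$. Choose $u:V\times[0,1]\to Z$ so that, for $v\in q$, the law of $u(v,\cdot)$ is the law of $w$ under the normalized restriction of $\nu$ to $\pi^{-1}q$. Put
\[
\bar u=\int_0^1u\,d\theta,\qquad g=\eta u,\qquad f=\eta\bar u .
\]
We replace $\nu$ by the image of $dv\,d\theta$ under $(v,\theta)\mapsto v+u(v,\theta)$. Over each cube this moves $v$ by $O(t)$, changes the mass by a factor $1+o(1)$, and preserves the law of $w$. So it changes $H$ by at most $(Ct+o(1))\cE$. By Lemma \ref{l:linear}, it also gives $|K_r*\bar u|\le(Ct+o(1))e$ for $1\le r\le2$.

Write $u'=u(v',\theta')$ and $g'=g(v',\theta')$. For $|v-v'|\le50$ we have $\eta(v)(u-u')=g-g'+O(\delta\tau(v))$. Hence, up to an error $(Ct+o(1))\cE^*$, the quantity $H$ equals
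\[
\frac12\int Q(v-v')[g-g']=\int Q_V[g-f]\,dv\,d\theta+(2\pi)^{-m}\int M(\xi)[\hat f(\xi)]\,d\xi .
\]
Here the integral on the left is over $v,\theta,v',\theta'$. In the same way, $\|K_r*f\|_2^2\le(Ct+o(1))\cE^*$ for $1\le r\le2$, and
\begin{align*}
\cE&\lesssim\int_{|v-v'|\le50}|g-g'|^2+R^{m-2}\\
&\lesssim\|g-f\|_2^2+\int\min(1,|\xi|^2)|\hat f|^2\,d\xi+R^{m-2}.
\end{align*}
Apply Lemma \ref{l:garding} to the real and imaginary parts of $\hat f(\xi)$. This is legitimate because $\hat K$ is purely imaginary. With \eqref{e:upper} we obtain $\cE\le(Ct+o(1))\cE+CR^{m-2}$. Choose first $t$ and then $\delta$ small, and absorb.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:defect}]
By Lemma \ref{l:tube}, $w$ is bounded on $S$. This gives $\beta_\nu(0,R)\lesssim1/R$. By Lemma \ref{l:plane} it also gives $\nu_{0,r}\to dv$ as $r\to\infty$.

For (2), rescale so that Proposition \ref{p:energy} applies and $t\le1$. Each point $x$ being counted has $e\gtrsim1$ on $D(\pi x,1)$, and these balls have bounded overlap. The constants here depend on $\nu,t,\kappa$.

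For the lower bound in (1), suppose $R_j\beta_\nu(0,R_j)\to0$ with $R_j\to\infty$. We can choose $m+1$ points of $S$, in general position at scale $R_j$, within bounded distance of both $V$ and the optimal plane. So that plane is a graph over $V$ of slope $O(1/R_j)$. For $r_j=\eps_jR_j\ge1$ with $\eps_j$ small, it follows that
\[
r_jh(0,4r_j)\lesssim\eps_j+\eps_j^{-m/2}R_j\beta_\nu(0,R_j).
\]
Letting $\eps_j\to0$ slowly, we get $r_j\to\infty$ and $r_jh(0,4r_j)\to0$. The optimal constants $c_j$ for $h(0,4r_j)$ are bounded, and we may assume $c_j\to c$.

In the integral defining the vector $b_j$ of Lemma \ref{l:tube}, replace $w$ by $c_j$ and then $\rho$ by $dv$. By Lemma \ref{l:alpha}(2) the total error is $O(r_jh(0,4r_j))$. Therefore
\[
b_j=r_j\int_V\nabla k(-v-c_j/r_j)\,dv+o(1)\longrightarrow Q_Vc .
\]
Lemma \ref{l:tube} now gives $Q_V[w-c]=Q_V[c]$ on $S$. Since $r_jh(0,4r_j)\to0$, there are points of $S$ with $w$ arbitrarily close to $c$. Hence $c=0$ and $S\subset V$. By Lemma \ref{l:plane}, $\nu$ is flat, a contradiction.
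\end{proof}

\section{Rectifiability from existence of densities}\label{s:rect}

In this section we prove Theorem \ref{t:main}. We start at a nearly flat scale of a purely unrectifiable measure, and stop when it ceases to resemble a Lipschitz graph. A typical stopping cube blows up to a measure as in Theorem \ref{t:defect}. The conclusions of that theorem then contradict a Carleson estimate.

\begin{theorem}\label{t:gap}
If $N$ is a Minkowski norm and $1\le m<n$, then $\Gamma(N,m)>1$.
\end{theorem}
\begin{proof}
Suppose not. By Lemma \ref{l:adm} and Theorem \ref{t:flat}, some admissible sequence $(\mu_i,E_i)$ converges to a flat measure. We may take its plane to be $\R^m\times\{0\}$. In this proof $x=(v,w)$, and $\pi x=v$. We usually suppress the index $i$. Let
\begin{gather*}
\Omega=[-3,3]^m\times\{|w|\le1\},\qquad E=E_i\cap\Omega,\\
\lambda=\mu_i|_E,\qquad\rho=\pi[\lambda],\qquad\rho'=\pi[\mu_i|_{\Omega\setminus E}].
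\end{gather*}
The total mass of $\rho$ is bounded, and the total mass $\|\rho'\|$ tends to $0$.

\emph{Step 1. Stopping time.}
Let $M$ be a large constant, fixed in Step 3. The \emph{stopping cubes} are the maximal dyadic cubes $J\subset[0,1)^m$ such that
\[
E\cap\pi^{-1}(J)=\emptyset\qquad\text{or}\qquad\diam(E\cap\pi^{-1}(3J))>M\ell(J).
\]
Since $E_i$ converges to the plane, their side lengths tend to $0$ uniformly as $i\to\infty$. Let $\cT$ be the family of dyadic subcubes of $[0,1)^m$ not contained in a stopping cube. Define the $1$-Lipschitz function
\[
d(v)=\inf_{I\in\cT}\big(\ell(I)+\dist(v,I)\big).
\]
Given $I\in\cT$, pass to an ancestor whose triple contains $v$ and $v'$, or use that $E$ is bounded. This shows that
\begin{equation}\label{e:graph}
|x-x'|\lesssim_M|v-v'|+d(v)\qquad\text{for }x,x'\in E .
\end{equation}
In particular, the part of $E$ over $\{d=0\}$ lies on a Lipschitz graph. It is $\lambda$-null by (A3), hence $\cH^m$-null by (A1). Every point of $[0,1)^m$ outside the stopping cubes lies in the projection of this part. So the stopping cubes cover almost all of $[0,1)^m$.

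\emph{Step 2. A Carleson estimate.}
For $I\in\cT$ put
\[
\beta(I)^2=\ell(I)^{-m-2}\inf_\Pi\int_{\pi^{-1}(3I)}\dist(x,\Pi)^2\,d\lambda .
\]
We claim that
\begin{equation}\label{e:carleson}
\sum_{I\in\cT}\beta(I)^2|I|\lesssim_M1 .
\end{equation}
Among the points of $E$ with $d(v)>0$, take a maximal set whose distinct points satisfy $|v-v'|\ge\min(d(v),d(v'))$. By \eqref{e:graph} it lies on the graph of a function $u$ with $\operatorname{Lip}(u)\lesssim_M1$. By maximality, $|w-u(v)|\lesssim_Md(v)$ holds $\lambda$-a.e. Also \eqref{e:graph} and (A1) give $\rho(D(v,d(v)))\lesssim_Md(v)^m$.

Note that $d\lesssim\ell(I)$ on $3I$. Let $A$ be the best $L^2$ affine approximation of $u$ on $CI$, for a large dimensional constant $C$. Its slope is $O_M(1)$. Averaging $|u-A|^2$ over $D(v,d(v)/2)$ and using Fubini's theorem gives
\[
\beta(I)^2|I|\lesssim_M\ell(I)^{-2}\int_{CI}|u-A|^2\,dv+\ell(I)^{-2}\int_{3I}d^2\,d\rho .
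\]
The first terms are summable by (R3). The second terms sum to $O(\|\rho\|)$, because $\ell(I)\gtrsim d(v)$ when $v\in3I$. This proves \eqref{e:carleson}.

\emph{Step 3. Many stopping cubes are not flat.}
Let $\cS=\cS_i$ be the family of stopping cubes containing a point at which the Hardy--Littlewood maximal functions of $\rho$ and $\rho'$ are at most $A_0$ and $\|\rho'\|^{1/2}$, respectively. By the weak $(1,1)$ inequality we can fix $A_0$, independent of $M$, so that $\sum_{J\in\cS}|J|\ge\frac12$ for large $i$. For $J\in\cS$ choose $x_J\in E$ over the parent of $J$.

Take any $J=J_i\in\cS_i$, and rescale $(\mu_i,E)$ by $T_{x_J,\ell(J)}$. The bound for $\rho'$ makes the new sequence admissible. Let $\nu\in\cU^m_N$ be a subsequential limit. It is also the limit of the rescalings of $\lambda$, and $\nu(\pi^{-1}D(0,1))\lesssim A_0$.

Suppose $\nu$ is flat. Then its plane is a graph of slope $O(A_0)$, and the rescalings of $E$ converge to it. So $E$ meets $\pi^{-1}(J)$ for large $i$. The parent of $J$ lies in $\cT$, so the part of $E$ over $3J$ stays bounded after rescaling. Its diameter is therefore at most $C(1+A_0)\ell(J)$ for large $i$, with $C$ independent of $M$. We fix $M>C(1+A_0)$. Then $J$ is not a stopping cube, a contradiction.

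Thus no such limit is flat. By compactness and Lemma \ref{l:plane}, there are $t,\kappa>0$ such that, for large $i$,
\begin{equation}\label{e:nonflat}
\beta_\lambda(x_J,t\ell(J))\ge\kappa\qquad\text{for all }J\in\cS_i .
\end{equation}

\emph{Step 4. A typical cube.}
For $J\in\cS$ and $l\ge1$, let $J^l\in\cT$ be the $l$-th ancestor of $J$, when it exists. Let $n_l(J)\ge1$ be the number of cubes of $\cS$ inside $J^l$ with the same size as $J$. Define
\[
\Xi(J)=\sum_l\beta(J^l)^2+\sum_{l:\ 4^{-l}\le\beta(J^l)\le2^{-l/2}}\frac{2^{lm}\beta(J^l)^2}{l\,n_l(J)} .
\]
For fixed $I$ and $l$, the sum of $2^{lm}|J|/n_l(J)$ over those $J\in\cS$ with $J^l=I$ is at most $|I|$. For fixed $I$, the sum of $1/l$ over those $l$ with $4^{-l}\le\beta(I)\le2^{-l/2}$ is bounded by an absolute constant. So \eqref{e:carleson} gives $\sum_{J\in\cS}\Xi(J)|J|\lesssim_M1$. We may therefore choose $J=J_i\in\cS_i$ with $\Xi(J_i)$ bounded. Let $\nu$ be a corresponding non-flat limit from Step 3.

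The set $E\cap\pi^{-1}(3J^l)$ contains $E\cap B(x_J,2^l\ell(J))$ and lies in $B(x_J,M2^l\ell(J))$. Hence, for each fixed $l$,
\begin{equation}\label{e:compare}
\beta_\nu(0,2^{l-1})\lesssim\liminf_i\beta(J^l)\le\limsup_i\beta(J^l)\lesssim_M\beta_\nu(0,M2^{l+1}).
\end{equation}
The first sum in $\Xi$ now shows that $\beta_\nu(0,r)\to0$ as $r\to\infty$. By Lemma \ref{l:plane} the blow-downs of $\nu$ are flat, so Theorem \ref{t:defect} applies.

Fix a large $l$. By Theorem \ref{t:defect}(1) and \eqref{e:compare}, $\beta(J^l)\sim2^{-l}$ for large $i$, with constants independent of $l$. Consider the points $x_{J'}$ of the cubes $J'$ counted by $n_l(J)$. After rescaling and passing to a subsequence, they converge to points $x\in\spt\nu\cap B(0,M2^l)$. By \eqref{e:nonflat} these satisfy $\beta_\nu(x,2t)\gtrsim\kappa$. Since the cubes $J'$ are distinct, boundedly many of the points lie in any unit ball. Theorem \ref{t:defect}(2) gives $n_l(J)\lesssim2^{l(m-2)}$ for large $i$.

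So each large $l$ contributes at least $c/l$ to the second sum in $\Xi(J_i)$ once $i$ is large, where $c>0$ does not depend on $l$. Since $\sum1/l=\infty$, this contradicts the boundedness of $\Xi(J_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $\delta(N)=\min_{1\le m<n}\Gamma(N,m)-1$. It is continuous and invariant by Lemma \ref{l:gamma}, and positive at Minkowski norms by Theorem \ref{t:gap}. By (F2), (1) implies (i), since the boundary of a norm ball centered at $0$ is null for every flat measure. Clearly (i) implies (ii), and (ii) implies (iii). Finally, (iii) implies (1) by Lemma \ref{l:gamma}.
\end{proof}

\section{A norm for which Preiss' theorem fails}\label{s:counter}

In this section we prove Theorem \ref{t:counter}. The idea is to replace a plane by a lattice of small $2$-spheres, and then to repeat this on each sphere. Each replacement raises the density at small scales. We cancel the increase exactly by splitting the mass into two equal parts a fixed number of times. The main work is to achieve this with a kernel that comes from a convex body.

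Call a continuous compactly supported function $f\ge0$ \emph{power concave} if $\{f>0\}$ is convex and $f^{1/d}$ is concave on it for some integer $d$. The same then holds for all larger $d$. Products of power concave functions of separate variables are power concave. So is the composition of a nonincreasing power concave function on $[0,\infty)$ with a norm.

Let $k$ be even and power concave on $\R^{n'}$, with $k(0)=1$. For large $d$, the set
\[
\{(u,x)\in\R^d\times\spt k:|u|\le k(x)^{1/d}\}
\]
is the unit ball of a norm $N$. For any measure $\mu'$ on $\R^{n'}$, Fubini's theorem gives
\begin{equation}\label{e:lift}
(\mathcal L^d\times\mu')\big(B_N((u,x),r)\big)=\omega_dr^d\int k\Big(\frac{y-x}r\Big)\,d\mu'(y).
\end{equation}
It therefore suffices to work with power concave kernels.

\subsection{A lattice of spheres}
We use a soft profile and a hard profile,
\[
\kappa_S(t)=(1-t)_+^6,\qquad\kappa_H(t)=p(t)^7 .
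\]
Here $p$ is smooth and concave on $[0,1]$, equals $1$ on $[0,0.98]$, and vanishes on $[1,\infty)$. For either profile $\kappa$, let $I=\int_{\R^2}\kappa(|v|)\,dv$ and
\[
\Phi(t)=\frac1I\int_{|v|\le t}\kappa(|v|)\,dv,\qquad\Theta(t)=\frac{t^2}I\sum_{z\in\Z^2}\kappa(t|z|).
\]
For $0<R\le\frac12$ define
\[
f_{\kappa,R}(t)=\frac{t^2}I\sum_{z\in\Z^2\setminus\{0\}}\kappa(t|z|)+\frac{\Phi(Rt)}{\pi R^2}.
\]
On a sphere $\Sigma\subset\R^3$ of diameter $Rh$, the points within distance $\varrho\le Rh$ of a given $x\in\Sigma$ have area $\pi\varrho^2$. Hence
\begin{equation}\label{e:model}
\sum_{z\ne0}\kappa\Big(\frac{h|z|}r\Big)+\frac1{\cH^2(\Sigma)}\int_\Sigma\kappa\Big(\frac{|x-y|}r\Big)d\cH^2(y)=\frac{Ir^2}{h^2}f_{\kappa,R}\Big(\frac hr\Big).
\end{equation}

\begin{lemma}\label{l:theta}
There is $c>0$ such that, for $j=0,1,2$ and $0<t\le1$, the $j$-th derivatives of $\Theta_S-1-ct^3$ and of $\Theta_H-1$ are $O(t^{4-j})$. Moreover, $\Theta_S'>0$ on $(0,1]$.
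\end{lemma}
\begin{proof}
Let $\hat\kappa$ be the radial Fourier transform in $\R^2$. By Poisson summation,
\[
\Theta(t)=I^{-1}\sum_{\xi\in2\pi\Z^2}\hat\kappa(|\xi|/t).
\]
Let $F$ be either $\kappa_H(|v|)$ or $\kappa_S(|v|)-e^{-6|v|}$. Then $v^\gamma F\in W^{4+|\gamma|,1}(\R^2)$ for $|\gamma|\le2$, so $\partial^\gamma\hat F=O(|\xi|^{-4-|\gamma|})$. The transform of $e^{-6|v|}$ is $12\pi(36+|\xi|^2)^{-3/2}$. Termwise differentiation gives the expansions.

The function $-\hat\kappa_S'(\varrho)/\varrho$ is a positive multiple of the Fourier transform of $\kappa_S(|x|)$ in $\R^4$. It is nonnegative by (R4), and positive for large $\varrho$ by the asymptotics above. Hence $\Theta_S'>0$.
\end{proof}

The next proposition provides the exact cancellation.

\begin{proposition}\label{p:cancel}
There are integers $q,J$ and numbers $R_0,\dots,R_q\in(0,\frac12]$ with the following properties. Put $\kappa_0=\kappa_H$ and $\kappa_1=\dots=\kappa_q=\kappa_S$, and let $\Psi=\prod_{i=0}^qf_{\kappa_i,R_i}$. Then $\prod_i(\pi R_i^2)^{-1}=2^J$. Moreover, there are nonincreasing power concave functions $\gamma_1,\dots,\gamma_J$ on $[0,\infty)$, supported in $[0,1/R_0]$ and with $\gamma_j(0)=1$, such that
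\begin{equation}\label{e:cancel}
\Psi\cdot\prod_{j=1}^J\frac{1+\gamma_j}2=1 .
\end{equation}
\end{proposition}
\begin{proof}
We first choose the parameters so that, for some $c\in(0,1)$,
\begin{equation}\label{e:convex}
\Psi'>0\quad\text{and}\quad\Psi\Psi''\ge c\,\Psi'^2\qquad\text{on }(0,0.98/R_0].
\end{equation}
On $[0,1]$ we have $\Phi_S(t)=1-(1-t)^7(1+7t)$. So for $0<t\le1$ and $j\le2$, the $j$-th derivative of $f_{\kappa_S,R}-\Theta_S$ is $O(Rt^{3-j})$. By Lemma \ref{l:theta} there are positive constants $R_*\le\frac12$, $t_0$, $c_1$, $C$ such that, for all $R\le R_*$, the function $G=\log f_{\kappa_S,R}$ satisfies
\[
G'\ge c_1t^2\ \text{ and }\ G''\ge-C\ \text{ on }(0,1],\qquad G''\ge c_1t\ \text{ on }(0,t_0].
\]
On $(0,1]$ we also have $f_{\kappa_H,R}=\Theta_H$, whose logarithm has $j$-th derivative $O(t^{4-j})$.

Take $q$ large and $R_i=7^{-i}R_*$ for $1\le i\le q$. Then $(\log\Psi)'\gtrsim qt^2$ on $(0,1]$. Also $(\log\Psi)''\ge0$ on $(0,t_0]$, and $(\log\Psi)''\gtrsim-q$ on $[t_0,1]$. For large $q$ it follows that
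\[
\frac{\Psi\Psi''}{\Psi'^2}=1+\frac{(\log\Psi)''}{((\log\Psi)')^2}\ge\frac12\qquad\text{on }(0,1].
\]
Fix such a $q$. Choose $R_0\le R_q/2$ so that $\prod_i(\pi R_i^2)^{-1}$ is a power $2^J$.

For $1\le t\le0.98/R_0$, the function $\Psi$ is a constant multiple of $t^2\prod_{i\ge1}\Phi_S(R_it)$. The $C^2$ function $\Phi_S$ is nondecreasing, and $\Phi_S''\ge0$ outside $(\frac17,1)$. At most one $R_it$ lies in that interval. So $\Psi''>0$ will follow from the product rule once we know that $(t^2\Phi_S)''>0$ for $t>0$. This is clear for $t\ge1$. For $0<t\le1$,
\[
(t^2\Phi_S)''=2\Phi_S+56\,t^2(1-t)^5(5-11t).
\]
This is positive for $t\le\frac5{11}$. For $t\ge\frac5{11}$ we have $2\Phi_S>1.8$, while
\[
56\,t^2(1-t)^5(11t-5)\le336\,t^3(1-t)^5\le336\cdot3^35^5/8^8<1.7 .
\]
By compactness, \eqref{e:convex} holds.

For $t\ge0.98/R_0$ we have $\Psi(t)=2^J\Phi_H(R_0t)$. Thus $\Psi$ increases from $1$ at $t=0$ to $2^J$ at $t=1/R_0$, and is constant afterwards. Define
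\[
\gamma_j=\min\{1,(2^j/\Psi-1)_+\}.
\]
Then \eqref{e:cancel} holds, and only power concavity remains to be checked. Where $0<\gamma_j<1$, put $y=2^{-j}\Psi\in(\frac12,1)$. Then
\[
\frac{\gamma_j\gamma_j''}{\gamma_j'^2}=(1-y)\Big(2-\frac{yy''}{y'^2}\Big).
\]
It suffices to bound this by a constant less than $1$. Indeed, for large $d$ the function $\gamma_j^{1/d}$ is then first constant, and afterwards concave and decreasing until it vanishes.

For $t\le0.98/R_0$, \eqref{e:convex} gives the bound $1-c/2$. For larger $t$, only $j=J$ occurs, and $y\ge0.98^2>0.96$. There $y'=P^8$, where $P$ is concave, being a multiple of $t^{1/8}p(R_0t)^{7/8}$. At points where $P'<0$, concavity gives
\[
1-y=\int_t^{1/R_0}P^8\le\frac{P^9}{9|P'|}.
\]
So in all cases $-(1-y)y''\le\frac89y'^2$. The quotient is therefore at most $2(1-y)+\frac89<0.97$.
\end{proof}

\subsection{Iteration}
Give $\R^3\times\R^3$ the norm $\|(a,a')\|=\max(|a|,|a'|)$. On $(\R^3\times\R^3)^{q+1}\times\R^J$ define the even power concave kernel
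\[
k(x^0,\dots,x^q,b)=\prod_{i=0}^q\kappa_i(\|x^i\|)\prod_{j=1}^J\gamma_j(|b_j|).
\]
We construct a product measure $\mu'=\mu^0\times\dots\times\mu^q\times\mu^b$. All factors use the same scales $1=h_1>r_1>h_2>r_2>\cdots$, which we choose inductively. Put $\eps_g=10^{-g}$. We describe one factor $\mu^i$, writing $\kappa=\kappa_i$ and $R=R_i$. Each smallness requirement is imposed for all $i$ at once.

Let $\Sigma_g$ be the sphere of diameter $Rh_g$ centered at $0$. It lies in the first copy of $\R^3$ if $g$ is odd, and in the second if $g$ is even. Divide it into finitely many small spherical triangles, each a $(1+\eps_g)$-bi-Lipschitz image of a planar region. Choose $r_g\le\eps_gR_0h_g$ so small that the $4r_g$-neighborhood of the edges contains less than a fraction $\eps_g$ of the area.

For $h_{g+1}\le\eps_gr_g$, let $P_g\subset\Sigma_g$ consist of the images of the points of $h_{g+1}\Z^2$ under these maps, omitting those within $2h_{g+1}$ of an edge. As $h_{g+1}\to0$, counting measure on $P_g$ multiplied by $h_{g+1}^2$ converges to a measure of density $1+O(\eps_g)$ with respect to area. We may therefore fix $h_{g+1}$ so that the following hold.
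\begin{enumerate}[(P1)]
\item Distinct points of $P_g$ are at distance at least $h_{g+1}/(1+\eps_g)$.
\item The cardinality of $P_g$ is $n_g=(1+O(\eps_g))\pi R^2h_g^2/h_{g+1}^2$.
\item All but a fraction $O(\eps_g)$ of the points of $P_g$ are \emph{interior}, meaning at distance at least $3r_g$ from the edges. Within distance $2r_g$ of an interior point, $P_g$ is a $(1+\eps_g)$-bi-Lipschitz copy of the lattice.
\item For $x\in\Sigma_g$ and $r\ge r_g/2$, the averages of $\kappa(|x-\cdot|/r)$ over $P_g$ and over $\Sigma_g$ agree up to a factor $1+O(\eps_g)$.
\end{enumerate}
For (P4), note that these functions are equicontinuous and that their averages are bounded below.

Let $\mu^i$ be the law of $\sum_gx_g$, where the $x_g$ are independent and uniformly distributed on $P_g$. Let $\mu^b$ be the law of $\sum_gh_g\omega_g$, where the $\omega_g$ are independent and uniformly distributed on $\{0,1\}^J$.

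\begin{lemma}\label{l:iterate}
There are constants $c_i>0$ such that the following hold as $g\to\infty$, uniformly for $r_{g+1}\le r\le r_g$. For $\mu^i$-a.e.\ $x$,
\[
\int\kappa_i\Big(\frac{\|y-x\|}r\Big)d\mu^i(y)=(c_i+o(1))\,r^2(\pi R_i^2)^{-g}f_{\kappa_i,R_i}\Big(\frac{h_{g+1}}r\Big).
\]
For every $b\in\spt\mu^b$,
\[
\int\prod_j\gamma_j\Big(\frac{|b_j'-b_j|}r\Big)d\mu^b(b')=(1+o(1))\,\frac{2^{-Jg}}{\Psi(h_{g+1}/r)}.
\]
\end{lemma}
\begin{proof}
By the Borel--Cantelli lemma, for a.e.\ $x$ the point $x_g$ is interior for all large $g$. Suppose the expansions of $x$ and $y$ first differ at the index $l$. The difference $x_{l+1}-y_{l+1}$ lies in the other copy of $\R^3$ and has length at most $h_{l+1}/2$. The later terms contribute at most $2h_{l+2}$. So (P1) gives
\[
\|x-y\|=(1+O(\eps_l))|x_l-y_l|\qquad\text{and}\qquad\|x-y\|\ge h_{l+1}/2 .
\]

Let $r_{g+1}\le r\le r_g$ and $w_g=(n_1\cdots n_g)^{-1}$. Points with $l<g$ do not contribute to the integral. By (P3), points with $l=g$ contribute $w_g$ times the lattice sum in \eqref{e:model}, with $h=h_{g+1}$. By (P4) and $h_{g+2}=o(r)$, points with $l>g$ contribute $w_g$ times the spherical average in \eqref{e:model}. These statements hold up to factors $1+o(1)$ in the masses and in the distances.

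Since $\kappa$ is monotone, the integral lies between $(1-o(1))W((1-o(1))r)$ and $(1+o(1))W((1+o(1))r)$, where
\[
W(r)=w_gIh_{g+1}^{-2}\,r^2f_{\kappa,R}(h_{g+1}/r).
\]
The function $f_{\kappa,R}$ is positive and continuous, with positive finite limits at $0$ and $\infty$. So the integral is $(1+o(1))W(r)$. By (P2) and $\sum\eps_g<\infty$, the sequence $w_gh_{g+1}^{-2}(\pi R^2)^g$ has a positive finite limit. This proves the first formula.

For the second, suppose the expansions of $b$ and $b'$ differ at an index at most $g$. Then $|b_j-b_j'|\ge h_g/2\ge r/R_0$ for some $j$, and the integrand vanishes. The remaining points have mass $2^{-Jg}$. Their digits after the index $g+1$ contribute $o(r)$ to $b'-b$. So on these points the average of the integrand is
\[
\prod_j\frac{1+\gamma_j(h_{g+1}/r)}2+o(1).
\]
The product is at least $2^{-J}$, and \eqref{e:cancel} finishes the proof.
\end{proof}

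\begin{proof}[Proof of Theorem \ref{t:counter}]
Multiply the formulas of Lemma \ref{l:iterate} and use Proposition \ref{p:cancel}. For $\mu'$-a.e.\ $x$ we obtain
\[
\lim_{r\downarrow0}r^{-2q-2}\int k\Big(\frac{y-x}r\Big)d\mu'(y)=\prod_ic_i .
\]
By \eqref{e:lift}, for every large $d$ a constant multiple $\mu$ of $\mathcal L^d\times\mu'$ satisfies $\theta^m_N(\mu,\cdot)=1$ a.e., with $m=d+2q+2$.

Let $a$ be a point of $\spt\mu$ at which the density exists. Consider a subsequential limit of $\mu_{a,h_g}$ as $g\to\infty$. On its support the coordinate $b_1$ takes exactly two values, $0$ and one of $\pm1$. So the limit is not flat. By (F1) and (F2), $\mu$ is purely $m$-unrectifiable.

The codimension is $4q+4+J$, independently of $d$. Larger codimensions are obtained by extending $N$ to a larger space.
\end{proof}

\end{document}
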